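# GENERIC LOSS OF SMOOTHNESS FOR THE SURFACE QUASI-GEOSTROPHIC EQUATION AND FOR IDEAL FLUIDS IN BOUNDED PLANAR DOMAINS

Claude

*Autonomous unpublished manuscript*

We prove that loss of smoothness is generic for the inviscid surface quasi-geostrophic (SQG) equation on the torus. For every $s>2$ other than $s=3$, a dense $G_\delta$ set of data in $H^s$ gives solutions whose $H^s$ norm becomes unbounded, in finite or infinite time. No symmetry or closeness to a steady state is assumed. We also prove Yudovich's conjecture, in the space $W^{1,p}$, for the Euler equation in every smooth bounded planar domain. There the vorticity gradient is generically unbounded on every material region, however small. Part of the SQG proof resembles a device from the statistics of transformed random fields: a nonlinear function of a field is expanded about the coarse part of that field, and the coefficient of the fine part is frozen.

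## 1. Introduction.

1.1. *Background.* In several models of two-dimensional fluids, a scalar is transported by an area-preserving flow which the scalar itself generates. Its distribution function is conserved, but its derivatives need not stay bounded. Yudovich conjectured that, for the Euler equation, a substantial set of flows have unbounded vorticity gradient; see Yudovich (2000) and Morgulis, Shnirelman and Yudovich (2008). We consider this question for SQG, and for the Euler equation in a general domain.

1.2. *The Euler equation.* For a long time growth was known only in special situations. Nadirashvili (1991) and Drivas, Elgindi and Jeong (2024) worked near stable steady states, and Kiselev and Šverák (2014) used symmetry. Koch (2002) showed that unbounded deformation by one flow produces growth for nearby data. Shnirelman (1997) and Said (2024) constructed Lyapunov functions from the high frequencies of the flow map.

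The closest work to ours is Alazard and Said (2026). They proved generic growth on the torus in $W^{1,p}$, $p>2$, and in $H^s$, $s>1$, with a corresponding result in the plane. Their main step shows that every nonzero datum in their class produces unbounded deformation. They remark that their planar identity can be extended to bounded domains. However, the main step is false in a general domain, since constant vorticity in an ellipse generates a periodic flow.

1.3. *The SQG equation.* Much less is known for SQG, whose study was begun by Constantin, Majda and Tabak (1994). Kiselev and Nazarov (2012) obtained arbitrarily large finite growth near a shear. He and Kiselev (2021) constructed symmetric solutions which either blow up or have unbounded derivatives. We know of no earlier result showing that such data are dense. The identity used by Alazard and Said on the torus relies on the transported scalar being the curl of the velocity, which fails for SQG.

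Part of our approach has a parallel in Chan and Wood (2004), who studied the increments of $g\{X(t)\}$ for a Gaussian field $X$. They expand $g$ about what remains of $X$ when its local increments are removed. The increments then carry a coefficient which can be frozen on small cells, and which decouples from them in the limit. We use a similar expansion for $g(\theta)$, where $\theta$ is the transported scalar and $g$ oscillates rapidly. Nonstationary phase takes the place of their asymptotic independence, and no theorem of their paper is needed.

The results are stated in Section 2 and proved in Section 4, using lemmas from Section 3.

## 2. Main results.

2.1. *Preliminaries.* Notation is collected in the Appendix. Both equations have the form

$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\psi. \tag{2.1}$$

Write $\theta_t$ for the solution and $\Phi_t$ for the flow of $u$. Then $\theta_t\circ\Phi_t=\theta_0$ and $\det D\Phi_t=1$, so $D\Phi_t$ and its inverse have the same operator norm.

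For *SQG* the domain is $\mathbf T^2=\mathbf R^2/(2\pi\mathbf Z)^2$ and $\psi=\Lambda^{-1}\theta$, so that $u=\mathcal R\theta$ with $\mathcal R=\nabla^\perp\Lambda^{-1}$. We use the standard local theory, which follows from the commutator estimates of Kato and Ponce (1988). If $s>2$ and $\theta_0\in H^s$, there is a unique maximal solution in $C([0,T^*);H^s)$, and its norm is unbounded if $T^*<\infty$. Define

$$\mathcal M(\theta_0)=\sup_{0\le t<T^*}\|\theta_t\|_{H^s}.$$

For the *Euler equation* the domain $\Omega\subset\mathbf R^2$ is bounded and connected, with smooth boundary. Here $-\Delta\psi=\theta$, so $\theta$ is minus the vorticity. The velocity is tangent to $\partial\Omega$, and its circulations around the holes are fixed arbitrarily.

Hölder continuous data give unique global solutions. On bounded time intervals, Hölder norms of $Du$ and $D\Phi_t$ are controlled by the Hölder norm of the datum [Kato (1967)]. Compactness and uniqueness then give the following property for $p>2$:

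(E) If $\theta_0^n$ is bounded in $W^{1,p}$ and converges uniformly to $\theta_0$, then $D\Phi^n_t\to D\Phi_t$ uniformly, for each $t$.

2.2. *The theorems.*

**THEOREM A.** *Let $s>2$, $s\ne3$. For SQG, the set of $\theta_0$ with $\mathcal M(\theta_0)=\infty$ is a dense $G_\delta$ subset of $H^s(\mathbf T^2)$.*

**THEOREM B.** *Let $\Omega$ be any domain as above, and let $2<p<\infty$. There is a dense $G_\delta$ set of $\theta_0\in W^{1,p}(\Omega)$ whose Euler solutions satisfy*

$$\sup_{t\ge0}\|\nabla\theta_t\|_{L^p(\Phi_t(U))}=\infty\quad\text{for every nonempty open }U\subset\Omega.$$

2.3. *Discussion.*

1. Neither theorem can hold for all data, because steady states exist.

2. Theorem A gives no rate, and does not decide between finite and infinite time. We have not settled the case $s=3$. Theorem B is proved only in $W^{1,p}$.

3. Two mechanisms are used. For Theorem B, and for $s<3$, we flatten the datum near a point and insert a small vortex. For $s>3$ flattening is too expensive in norm, and we perturb the profile of the datum across its closed level curves. This creates thin jets along the curves. Their effect cannot cancel over long times, because the distribution function of $\theta$ is conserved.

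4. Lemmas 3.2 and 3.3 are versions of Koch's (2002) argument. Combining that argument with Baire's theorem follows Alazard and Said (2026), who in turn follow Hani (2014). The geometric optics in Lemma 3.2 is in the spirit of Friedlander and Shvydkoy (2005). Lemma 3.4 localizes the dilation identity of Shankar (2017), which Alazard and Said used in the plane.

5. Winding numbers as a measure of twisting appear in Drivas, Elgindi and Jeong (2024). Alazard and Said describe an earlier attempt based on testing against a function of the vorticity near an extremum. The new element here is the almost conserved quantity of Steps 4 and 5.

## 3. Some lemmas.

The first lemma is the freezing principle.

**LEMMA 3.1.** *Let $m\in C_c^\infty(\mathbf R^2)$. Let $b$ be continuous and $\varphi$ real and $C^1$, with $b$, $\nabla\varphi$ and $e^{in\varphi}$ periodic. Then*

$$\|m_n(be^{in\varphi})-m(\nabla\varphi)be^{in\varphi}\|_\infty\to0\qquad\text{as }n\to\infty,$$

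*uniformly over bounded equicontinuous families of $(b,\nabla\varphi)$. The left side is at most $C_mn^{-1}(\|\nabla b\|_\infty+\|b\|_\infty\|D^2\varphi\|_\infty)$ when these norms are finite.*

PROOF. Write $m(\xi)=\int k(y)e^{-i\xi\cdot y}dy$, with $k$ a Schwartz function. The difference at $x$ equals

$$e^{in\varphi(x)}\int k(y)\big[b(x-y/n)e^{in\{\varphi(x-y/n)-\varphi(x)\}}-b(x)e^{-iy\cdot\nabla\varphi(x)}\big]dy.$$

Both claims follow from Taylor's theorem and the decay of $k$. □

**LEMMA 3.2.** *For SQG with $s>2$, suppose that $\mathcal M\le M$ on the closed ball of radius $2r$ about $\theta_*$. Then there is an $L$ such that $\|D\Phi_t\|_\infty\le L$ for all $t\ge0$, whenever $\|\theta_0-\theta_*\|_{H^s}\le r$.*

PROOF. Fix $\theta_0$, a bounded time interval, $\xi\in\mathbf Z^2\setminus\{0\}$ and a smooth real $\chi$ with $\|\chi\|_2=1$. Put $\epsilon_n=r(n|\xi|)^{-s}$, and let $\theta^n$ start from $\theta_0+\epsilon_n\chi\cos(n\xi\cdot x)$. For large $n$ this datum lies in the larger ball. The function $d=(\theta^n-\theta)/\epsilon_n$ satisfies

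$$\partial_td+u^n\cdot\nabla d+\mathcal Rd\cdot\nabla\theta=0, \tag{3.1}$$

so it is bounded in $L^2$.

Put $\varphi=\xi\cdot\Phi_t^{-1}$ and $q=\nabla^\perp\varphi\cdot\nabla\theta/|\nabla\varphi|$. Let $q_n$ be the spatial mollification of $q$ at scale $1/n$. Solve $(\partial_t+u\cdot\nabla)b=-iq_nb$ with initial value $\chi$, and put $z=\operatorname{Re}(be^{in\varphi})$. The functions $b$ converge uniformly as $n\to\infty$. Also $|b|=|\chi\circ\Phi_t^{-1}|$ and $\|\nabla z\|_\infty\le Cn$.

Take $\varpi\in C_c^\infty(\mathbf R^2\setminus\{0\})$ equal to 1 on the range of $\nabla\varphi$. Apply Lemma 3.1 to $\varpi$ and to $i\varpi(\zeta)\zeta^\perp/|\zeta|$. Since $\mathcal R$ is bounded on $L^2$, we obtain

$$\|(\partial_t+u\cdot\nabla)z+\mathcal Rz\cdot\nabla\theta\|_2\to0.$$

Moreover $(u^n-u)\cdot\nabla z=\epsilon_n\mathcal Rd\cdot\nabla z=O(n^{1-s})$ in $L^2$. The energy estimate for (3.1) now gives $\|d-z\|_2\to0$.

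Choose an even $m\in C_c^\infty$ with $0\le m(\zeta)\le|\zeta|^s$ and with equality on the range of $\nabla\varphi$. By Lemma 3.1 and the Riemann–Lebesgue lemma,

$$2M\ge\epsilon_nn^s\|m_nd\|_2\longrightarrow\frac{r}{\sqrt2|\xi|^s}\Big(\int|D\Phi_t^{-T}\xi|^{2s}\chi^2\Big)^{1/2}.$$

Since $\chi$ and $\xi$ are arbitrary, we may take $L=(3M/r)^{1/s}$. □

For the Euler equation and an open disc $U\subset\Omega$, define

$$\mathcal M_U(\theta_0)=\sup_{t\ge0}\|\nabla\theta_t\|_{L^p(\Phi_t(U))}=\sup_{t\ge0}\|D\Phi_t^{-T}\nabla\theta_0\|_{L^p(U)}.$$

**LEMMA 3.3.** *Suppose that $\mathcal M_U\le M$ on a closed ball of radius $2r$ in $W^{1,p}$. Then $|D\Phi_t|\le2M/r$ on $U$, for all $t\ge0$ and all data in the concentric ball of radius $r$.*

PROOF. Take a nonzero $\chi\in C_c^\infty(U)$ and a unit vector $\xi$. Let $\eta_n$ be the multiple of $\chi\cos(n\xi\cdot x)$ of norm $r$. Then $\eta_n\to0$ uniformly. Applying (E) to $\theta_0+\eta_n$ gives $\limsup_n\|D\Phi_t^{-T}\nabla\eta_n\|_p\le2M$. Since $|\sin(n\xi\cdot x)|^p$ converges weakly to a positive constant, this reads

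$$r\|\chi D\Phi_t^{-T}\xi\|_p\le2M\|\chi\|_p.$$

The result follows because $\chi$ and $\xi$ are arbitrary. □

In the next lemma, $\nu=1$ for SQG and $\nu=2$ for the Euler equation. Fix a nonzero $\eta_0\in C_c^\infty(B(0,1))$ with zero integral.

**LEMMA 3.4.** *Let $\Theta$ be smooth and constant on a disc $B(x_0,R)$ in the domain, with $R<1$, and let $L\ge1$. There are positive constants $Q$, $C$ and $d_0$ with the following property. Suppose that $d<d_0$, $0<\epsilon\le1$ and*

$$\theta_0=\Theta+\eta,\qquad \eta(x)=\epsilon\,\eta_0\{(x-x_0)/d-Qe_1\}.$$

*If the solution is global and $|D\Phi_t|\le L$ on $B(x_0,R)$ for all $t\ge0$, then $\epsilon\le Cd^{3-\nu}$.*

PROOF. Put $c=\Phi_t(x_0)$ and $\eta_t=\eta\circ\Phi_t^{-1}$. Regard $\eta_t$ as a compactly supported function on $\mathbf R^2$. The image of $B(x_0,\rho)$ contains $B(c,\rho/L)$ for every $\rho\le R$. Hence the support of $\eta_t$ has diameter at most $2Ld$, and the distance of its points from $c$ is between $(Q-1)d/L$ and $(Q+1)Ld$.

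Let $G(y)=(2\pi|y|)^{-1}$ if $\nu=1$, and $G(y)=-(2\pi)^{-1}\log|y|$ if $\nu=2$. Split $\psi=\psi^0+\psi^1$, where $\psi^1=G*\eta_t$. Since $\theta_t-\eta_t$ is constant on $B(c,R/L)$, we have

$$|D^3\psi^0|\le C\quad\text{on }B(c,R/(2L)), \tag{3.2}$$

uniformly in $t$, $d$ and $\epsilon$. Indeed, when $\nu=2$, $\nabla\psi^0$ is bounded and harmonic on $B(c,R/L)$. When $\nu=1$, the periodic kernel of $\Lambda^{-1}$ is smooth off the lattice, and differs from $G$ by a smooth function near 0.

Put $f=\Phi_t-c$ and $H(y)=\psi(c+y)-\psi(c)-y\cdot\nabla\psi(c)$, so that $\partial_tf=\nabla^\perp H(f)$. Define

$$S_t(x)=\tfrac12\int_{[x_0,x]}f\wedge df,$$

where the integral is along the straight segment. Then $S_t$ is bounded on $B(x_0,R)$ uniformly in $t$. Integration by parts along the segment gives

$$\partial_tS_t=-(H-\tfrac12y\cdot\nabla H)\circ f.$$

The operator $1-\frac12y\cdot\nabla$ annihilates quadratic forms. By (3.2), $\psi^0$ therefore contributes only $O(|y|^3)$. Using $\int\eta_t=0$, and writing $y=x-c$, we get

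$$-\frac d{dt}\int\eta S_t=\int\eta_t\big(\psi^1-\tfrac12y\cdot\nabla\psi^1\big)-\tfrac12\nabla\psi^1(c)\cdot\int y\eta_t+O(\epsilon Q^3d^5). \tag{3.3}$$

Symmetrizing the double integral shows that the first term on the right is $\frac54\int\eta_t\,G*\eta_t$ if $\nu=1$, and $\int\eta_t\,G*\eta_t$ if $\nu=2$. By Plancherel's theorem and Hölder's inequality,

$$\int\eta_t\,G*\eta_t\ge\|\eta_t\|_2^{2+\nu}\|\nabla\eta_t\|_2^{-\nu}\ge c'L^{-\nu}\epsilon^2d^{2+\nu}.$$

Since $\eta_t$ has zero integral, for large $Q$ we have

$$\Big|\int y\eta_t\Big|\le C_L\epsilon d^3,\qquad|\nabla\psi^1(c)|\le C_L\epsilon d^3(Qd)^{\nu-4}.$$

Fix $Q$ so large that the second term in (3.3) is at most half the first. Then (3.3) is at least $c''\epsilon^2d^{2+\nu}-C\epsilon d^5$ for all $t$. This bound cannot be positive, because $\int\eta S_t$ is bounded. □

## 4. Proofs.

PROOF OF THEOREM A. There are six steps, of which Steps 2–6 concern $s>3$.

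STEP 1. Reduce the problem to excluding a ball on which $\mathcal M$ is bounded, and treat $2<s<3$.

STEP 2. Construct a datum in this ball and a winding functional $V(t)$ which is bounded in time.

STEP 3. Linearize integrals of an oscillating function of $\theta_t$.

STEP 4. Construct a corrector for $V$ on each long time interval.

STEP 5. Show that the corrected functional is almost constant on that interval.

STEP 6. Deduce that $V$ is unbounded.

PROOF OF STEP 1. Each set $\{\mathcal M\le M\}$ is closed. To see this, let $\theta_0^n\to\theta_0$ with $\mathcal M(\theta_0^n)\le M$. The solutions $\theta^n$ are global, and the energy estimate for (3.1) gives $\theta_t^n\to\theta_t$ in $L^2$ for $t<T^*$. Hence $\|\theta_t\|_{H^s}\le M$.

By Baire's theorem it is enough to obtain a contradiction from the hypothesis of Lemma 3.2. Assume that hypothesis from now on, and let $L$ be the resulting bound.

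Suppose that $2<s<3$. Take a smooth $\Theta_0$ within $r/4$ of $\theta_*$, and a critical point $x_0$ of $\Theta_0$. Take a smooth compactly supported $\zeta$ equal to 1 on the unit disc, and put

$$\Theta=\Theta_0-\zeta\{(x-x_0)/R\}\,\{\Theta_0-\Theta_0(x_0)\}. \tag{4.1}$$

Interpolation between $L^2$ and $H^3$ gives $\|\Theta-\Theta_0\|_{H^s}=O(R^{3-s})$. Fix $R$ so that this is at most $r/4$.

The perturbation in Lemma 3.4 has norm at most $C\epsilon d^{1-s}$. We may therefore take $\epsilon$ to be a small fixed multiple of $d^{s-1}$. The conclusion $\epsilon\le Cd^2$ is then false for small $d$. □

For the remaining steps let $s>3$, and fix $0<\alpha<\min(1,s-3)$. For data in the ball, $\theta_t$ and $u_t$ are bounded in $C^{2,\alpha}$ uniformly in time.

We shall choose a large integer $T$, then a cutoff $\chi$, and finally a large integer $N$. The constants $c_0$, $C_0$ and $C_1$ depend on none of these, and $C_T$ depends on $T$ but not on $\chi$ or $N$. Other constants, and the symbols $O$ and $o$, may depend on $T$ and $\chi$. All estimates are for large $N$ and are uniform in time. Put

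$$\kappa=\alpha^2/3,\qquad\mu=N^{1-\alpha/3},\qquad\lambda=N^{1-\kappa/(2s+4)}.$$

Then

$$\mu^{-1-\alpha}\le N^{-1-\kappa},\qquad\mu^\alpha=N^{\alpha-\kappa},\qquad\lambda^{-j}\le N^{-j+\kappa/2}\quad(0\le j\le s+2). \tag{4.2}$$

PROOF OF STEP 2. Choose a smooth $\Theta$ within $r/2$ of $\theta_*$ which has a nondegenerate local maximum, at $x_*$ say. Nearby level curves are closed and surround $x_*$. Fix compact intervals $I\subset\operatorname{int}I'$ of such levels. Let $\mathcal A$ be the annulus formed by the curves with level in $I$, and pick $x_1\in\mathcal A$ on the middle level.

Let $\chi$ be real, smooth and supported within a small distance $w$ of $\Theta(x_1)$, with $\int_{\mathcal A}\chi(\Theta)^2=1$. Define

$$\theta_0=\Theta+\epsilon N^{-s}\chi(\Theta)\cos(N\Theta)\,\mathbf 1_{\mathcal A}.$$

Interpolation between integer orders gives $\limsup_N\|\theta_0-\Theta\|_{H^s}\le C\epsilon$, with $C$ independent of $\chi$. Fix $\epsilon>0$ so that $C\epsilon<r/2$. Then $\theta_0$ lies in the ball of radius $r$.

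On $\mathcal A$, $\theta_0$ is obtained from $\Theta$ by a change of levels which tends to the identity in $C^{2,\alpha}$. In particular, the two functions have the same level curves. Since $|D\Phi_t|\le L$, the gradient $|\nabla\theta_t|$ is bounded above and below on $\mathcal A_t=\Phi_t(\mathcal A)$.

Put $g(h)=\chi(h)e^{iNh}$. By area preservation,

$$\mathfrak m=\int_{\mathcal A_t}g(\theta_t)$$

does not depend on $t$. Expand $g(\theta_0)$ about $\Theta$. By nonstationary phase, $\int_{\mathcal A}g(\Theta)$ decays faster than any power of $N$. The linear term gives

$$\mathfrak m=\{i\epsilon/2+o(1)\}N^{1-s}. \tag{4.3}$$

Lift the flow to $\mathbf R^2$, where it is $L$-bi-Lipschitz. Let

$$a_t(y)=\arg\{y-\Phi_t(x_*)\},\qquad W_t(x)=a_t\{\Phi_t(x)\}-a_0(x).$$

Branches are followed continuously in time, with $W_0=0$. Then $W_t$ is single-valued on $\mathcal A$. The annulus $\mathcal A_t$ stays a fixed distance from $\Phi_t(x_*)$, so $\nabla W_t$ is bounded uniformly in $t$. Consequently

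$$V(t)=\int_{\mathcal A}g(\theta_0)\{W_t-W_t(x_1)\}\quad\text{is bounded in }t. \tag{4.4}$$

□

PROOF OF STEP 3. Let $\bar\theta$ be the mollification of $\theta=\theta_t$ defined in the Appendix, and put $\delta=\theta-\bar\theta$.

Consider functions $\beta$, depending on $N$ and $t$, which are defined near the part of $\mathcal A_t$ where $\chi(\theta)$ is supported. Call $\beta$ *slow* if $|D^j\beta|=O(\lambda^j)$ for every $j\ge0$. Put $F_\beta=\chi(\bar\theta)\beta e^{iN\bar\theta}$ on $\mathcal A_t$, and extend it by zero. We claim that, for slow $\beta$,

$$\int_{\mathcal A_t}g(\theta)\beta=iN\int\delta F_\beta+O(\|\beta\|_\infty\lambda^{-s}+N^{-2s}). \tag{4.5}$$

If in addition $|\nabla\beta|=O(N^{1-\kappa})$, we claim that

$$\Big|\int\delta F_\beta\Big|\le\{C_1\|F_\beta\|_2+o(1)\}N^{-s} \tag{4.6}$$

and

$$N\int(\Lambda^{-1}\delta)F_\beta=\int\frac{\delta F_\beta}{|\nabla\bar\theta|}+O(N^{-s-\kappa/2}). \tag{4.7}$$

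To prove (4.5), write

$$g(\theta)=g(\bar\theta)+\{iN\chi(\bar\theta)+\chi'(\bar\theta)\}e^{iN\bar\theta}\delta+O(N^2\delta^2).$$

In $\int g(\bar\theta)\beta$, integrate by parts repeatedly with the operator $(iN)^{-1}|\nabla\bar\theta|^{-2}\nabla\bar\theta\cdot\nabla$. Its coefficients, apart from the factor $N^{-1}$, are slow. Each integration therefore gains a factor $\lambda/N$, and the integral is $O(N^{-2s})$. By (A.1), the term containing $\chi'$ and the quadratic remainder contribute $O(\|\beta\|_\infty\lambda^{-s})$.

Next, fix an even $\varpi\in C_c^\infty(\mathbf R^2\setminus\{0\})$ with $0\le\varpi\le1$, equal to 1 at all values of $\nabla\bar\theta$ on $\mathcal A_t$. Put $m(\xi)=\varpi(\xi)/|\xi|$. Lemma 3.1 gives

$$F_\beta=\varpi_NF_\beta+O(N^{-\kappa}),\qquad m_NF_\beta=F_\beta/|\nabla\bar\theta|+O(N^{-\kappa}).$$

The $H^s$ bound gives $\|\varpi_N\delta\|_2\le C_1N^{-s}$. Together with (A.1) and (4.2), this proves (4.6). Finally $N\Lambda^{-1}\varpi_N=m_N$, and the errors in (4.7) are $O(N^{1-\kappa}\lambda^{-s-1})=O(N^{-s-\kappa/2})$. □

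PROOF OF STEP 4. Let $t_0\ge0$ be an integer, and put $t_1=t_0+TN$ and $X_t=\nabla^\perp\theta_t$. For $t_0\le t\le t_1$ we construct a single-valued function $Z_t$ on $\mathcal A_t$, with $Z_{t_1}=0$, such that $B_t=a_t+Z_t$ satisfies

$$|\nabla B|\le C_T,\qquad[\nabla B]_\alpha=O(N^{\alpha-\kappa}), \tag{4.8}$$

$$\partial_tB+u\cdot\nabla B=N^{-1}\frac{X\cdot\nabla B}{|X|}+O(N^{-1-\kappa}). \tag{4.9}$$

We also show that, for some real $\mathfrak n\ge c_0T$,

$$|Z_{t_0}-z|\le C_0,\qquad\text{where }z=W_{t_1}(x_1)-W_{t_0}(x_1)+\mathfrak n, \tag{4.10}$$

on the level curve through $\Phi_{t_0}(x_1)$.

*Coordinates.* Write $\Phi_{t,t'}=\Phi_{t'}\circ\Phi_t^{-1}$. This map carries $X_t$ to $X_{t'}$. Hence the period $P(h)$ of the orbit of $X_t$ on level $h\in I'$ is independent of $t$. It is the absolute value of the derivative of the enclosed area, so it is bounded below and bounded in $C^{1,\alpha}$.

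For each integer $j$, let $p_j(h)$ be an integral curve of $\nabla\theta_j/|\nabla\theta_j|^2$ crossing the annulus, with $\theta_j\{p_j(h)\}=h$. Define

$$k_j(h,\phi)=\exp\{-\phi P(h)X_j\}\,p_j(h),\qquad(h,\phi)\in I'\times\mathbf R/\mathbf Z,$$

where $\exp$ denotes the flow of a vector field. The angle $\phi$ runs anticlockwise. Since $X_j$ is bounded in $C^{1,\alpha}$ and $|\det Dk_j|=P$, the derivatives of $k_j$ and $k_j^{-1}$ are bounded in $C^\alpha$, uniformly in $j$.

Write $\mathsf T[\tau](h,\phi)=(h,\phi+\tau(h))$. There are functions $\omega_j$ such that

$$\Phi_{j,j+1}\circ k_j=k_{j+1}\circ\mathsf T[\omega_j].$$

Their derivatives are uniformly bounded in $C^\alpha$, because $u$ is bounded in $C^{2,\alpha}$. Put $\tau_j=\sum_{t_0\le i<j}\omega_i$. Then $\mathsf T[\tau_j]=k_j^{-1}\circ\Phi_{t_0,j}\circ k_{t_0}$. Since $|D\Phi_{t_0,j}|\le L^2$, the functions $\tau_j'$ are uniformly bounded.

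*Smoothing the twist.* Let $S$ denote convolution in $h$ with a smooth, even, compactly supported probability density at scale $1/\mu$. On $I$,

$$|S\omega_j-\omega_j|\le C\mu^{-1-\alpha},\qquad|(S\tau_j)'|\le C,\qquad[(S\tau_j)']_\alpha\le C\mu^\alpha.$$

For $j\le t\le j+1$, define

$$k_t^*=\Phi_{j,t}\circ k_j\circ\mathsf T[S\tau_j+(t-j)(S\omega_j-\omega_j)].$$

The definitions agree at integer times. The derivatives of $k_t^*$ and its inverse are bounded, and their $\alpha$-Hölder seminorms are $O(\mu^\alpha)$. By (4.2),

$$\partial_\phi k_t^*=-P\,X_t\circ k_t^*,\qquad\partial_tk_t^*=u\circ k_t^*+O(N^{-1-\kappa}). \tag{4.11}$$

Also $k_t^*=\Phi_{t_0,t}\circ k_{t_0}\circ\mathsf T[e_t]$, where $e_t$ is continuous in $t$, $e_{t_0}=0$ and $|e_t|=O(N^{-\kappa})$.

*The corrector.* Let $\sigma_{t,t'}$ be the flow of

$$\dot h=0,\qquad\dot\phi=\frac1{NP(h)\,|X_t\{k_t^*(h,\phi)\}|}. \tag{4.12}$$

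After multiplication by $N$, the right side has bounded gradient, and that gradient has Hölder seminorm $O(\mu^\alpha)$. The time interval has length $TN$. Gronwall's inequality therefore gives $|D\sigma|\le C_T$ and $[D\sigma]_\alpha=O(\mu^\alpha)$. Define

$$B_t=a_{t_1}\circ k_{t_1}^*\circ\sigma_{t,t_1}\circ(k_t^*)^{-1},$$

following the branch continuously along trajectories. Both $B_t$ and $a_t$ increase by $2\pi$ around a level curve, so $Z_t=B_t-a_t$ is single-valued.

The chain rule gives (4.8). By (4.11) and (4.12), $B$ is constant along curves with velocity $u-N^{-1}X/|X|+O(N^{-1-\kappa})$. This gives (4.9).

For (4.10), parametrize the level curve through $x_1$ by $x(\phi)=\Phi_{t_0}^{-1}k_{t_0}(h_1,\phi)$, with $x(\phi_1)=x_1$. The function

$$a_t\{\Phi_tx(\phi)\}-a_t(\Phi_tx_1)-2\pi(\phi-\phi_1)$$

is periodic in $\phi$, vanishes at $\phi_1$ and has bounded derivative. It is therefore bounded independently of $t$, $T$, $\chi$ and $N$.

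On this curve, $\sigma_{t_0,t_1}$ acts by $\phi\mapsto\phi+n(\phi)$. By (4.12), $2\pi n\ge c_0T$. The oscillation of $n$ is at most 1, since the map is a lift of a circle homeomorphism. Now

$$Z_{t_0}\{k_{t_0}(h_1,\phi)\}=a_{t_1}\{\Phi_{t_1}x(\phi+n(\phi)+e_{t_1})\}-a_{t_0}\{\Phi_{t_0}x(\phi)\}.$$

Thus (4.10) holds with $\mathfrak n=2\pi n(\phi_1)$. □

PROOF OF STEP 5. Mollify $B$ locally, and put $b=\bar B$. Since $a_t$ is harmonic and the kernel is radial, $b=a_t+\bar Z_t$. Define

$$J(t)=\int_{\mathcal A}g(\theta_0)\{W_t+\bar Z_t\circ\Phi_t\}.$$

This function is continuous and piecewise $C^1$, with

$$J'(t)=\int_{\mathcal A_t}g(\theta)(\partial_t+u\cdot\nabla)b.$$

Put $\beta=\nabla^\perp\bar\theta\cdot\nabla b$. By (4.8), $\beta$ is slow and

$$|\nabla\beta|=O(\lambda^{1-\alpha}N^{\alpha-\kappa})=O(N^{1-\kappa}).$$

Since $u-\bar u=\mathcal R\delta$, we may write

$$(\partial_t+u\cdot\nabla)b=\mathcal R\delta\cdot\nabla b+\frac{\beta}{N|\nabla\bar\theta|}+E, \tag{4.13}$$

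where $E=(\partial_t+\bar u\cdot\nabla)b-\beta/(N|\nabla\bar\theta|)$ is slow.

To estimate $E$, mollify (4.9). As in Constantin, E and Titi (1994),

$$\big(\overline{u\cdot\nabla B}-\bar u\cdot\nabla b\big)(x)=\int K_\lambda(y)\{u(x-y)-\bar u(x)\}\cdot\{\nabla B(x-y)-\nabla B(x)\}\,dy.$$

This is $O(\lambda^{-1-\alpha}N^{\alpha-\kappa})$. Because $X/|X|$ is Lipschitz, the mollification of $X\cdot\nabla B/|X|$ differs from $\beta/|\nabla\bar\theta|$ by $O(\lambda^{-1})$. Hence $\|E\|_\infty=O(\lambda^{-1-\alpha}N^{\alpha-\kappa})$. From (4.5), (A.1) and (4.2),

$$\int_{\mathcal A_t}g(\theta)E=O(N\lambda^{-s}\|E\|_\infty+N^{-2s})=O(N^{-s-\kappa/2}).$$

Consider next the first term of (4.13). Replacing $g(\theta)$ by $g(\bar\theta)$ costs $O(N\lambda^{-2s})$. Now integrate by parts, using $\nabla^\perp\cdot\nabla b=0$, and apply (4.7):

$$\begin{aligned}\int_{\mathcal A_t}g(\bar\theta)\,\mathcal R\delta\cdot\nabla b&=-\int_{\mathcal A_t}(\Lambda^{-1}\delta)\,g'(\bar\theta)\beta\\&=-iN\int(\Lambda^{-1}\delta)F_\beta+O(\lambda^{-s-1})\\&=-i\int\frac{\delta F_\beta}{|\nabla\bar\theta|}+O(N^{-s-\kappa/2}).\end{aligned}$$

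For the second term of (4.13), apply (4.5) to the slow function $\beta/|\nabla\bar\theta|$:

$$\int_{\mathcal A_t}\frac{g(\theta)\beta}{N|\nabla\bar\theta|}=i\int\frac{\delta F_\beta}{|\nabla\bar\theta|}+O(N^{-1}\lambda^{-s}).$$

The two leading terms cancel. Therefore $J'=O(N^{-s-\kappa/2})$, and

$$J(t_1)-J(t_0)=o(N^{1-s}). \tag{4.14}$$

□

PROOF OF STEP 6. Since $Z_{t_1}=0$, the definitions of $V$, $J$ and $z$ give the exact identity

$$V(t_1)-V(t_0)=\mathfrak m\mathfrak n+\int_{\mathcal A_{t_0}}g(\theta_{t_0})(\bar Z_{t_0}-z)+J(t_1)-J(t_0). \tag{4.15}$$

Choose $T$ so that

$$\epsilon c_0T/4\ge C_1(C_0+1)+2.$$

Next we choose the width $w$ of the support of $\chi$. Every point of $\mathcal A_{t_0}$ where $\chi(\bar\theta)\ne0$ is joined to the curve in (4.10) by a gradient line of length at most $Cw+o(1)$. Here $C$ is independent of $\chi$, as is the bound on $\nabla Z$ supplied by (4.8). For small $w$ and large $N$, we therefore have $|\bar Z_{t_0}-z|\le C_0+1$ at all such points. Fix this $w$ and a corresponding $\chi$.

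The function $\bar Z_{t_0}-z$ is slow and has bounded gradient. By area preservation, $\int_{\mathcal A_{t_0}}\chi(\bar\theta)^2=1+o(1)$. Thus (4.5) and (4.6) bound the modulus of the integral in (4.15) by

$$\{C_1(C_0+1)+o(1)\}N^{1-s}.$$

By (4.3), $\operatorname{Im}(\mathfrak m\mathfrak n)\ge(\epsilon c_0T/4)N^{1-s}$ for large $N$. Using (4.14), we can now fix $N$ such that

$$\operatorname{Im}\{V(t_0+TN)-V(t_0)\}\ge N^{1-s}\qquad\text{for every integer }t_0\ge0.$$

Summing over consecutive intervals shows that $V$ is unbounded. □

This contradicts (4.4), and Theorem A follows. □

PROOF OF THEOREM B. Fix an open disc $U\subset\Omega$. By (E), $\mathcal M_U$ is a supremum of continuous functions on $W^{1,p}$. Hence each set $\{\mathcal M_U\le M\}$ is closed.

Suppose that one of these sets contains a closed ball of radius $2r$. Take a smooth $\Theta_0$ within $r/4$ of its centre, and any $x_0\in U$. Define $\Theta$ by (4.1). Then $\|\Theta-\Theta_0\|_{W^{1,p}}=O(R^{2/p})$. Fix $R$ so that this is at most $r/4$ and $B(x_0,R)\subset U$.

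The perturbation in Lemma 3.4 has norm at most $C\epsilon d^{2/p-1}$. If $\epsilon$ is a small fixed multiple of $d^{1-2/p}$, then $\Theta+\eta$ lies in the ball of radius $r$. Lemmas 3.3 and 3.4 give $\epsilon\le Cd$, which is false for small $d$.

Thus each set $\{\mathcal M_U\le M\}$ is nowhere dense. Let $M$ range over the integers and $U$ over a countable base of discs. Baire's theorem completes the proof. □

## APPENDIX: NOTATION

We write $\nabla^\perp=(-\partial_2,\partial_1)$, $x\wedge y=x_1y_2-x_2y_1$ and $e_1=(1,0)$. The inverse transpose of a matrix $A$ is $A^{-T}$. The norm of $W^{1,p}$ is $\|f\|_p+\|\nabla f\|_p$, and $\|f\|_{H^s}=\|(1-\Delta)^{s/2}f\|_2$. The Hölder seminorm $[\cdot]_\alpha$ on an annulus is taken with respect to its path metric.

On $\mathbf T^2$, the operator $\Lambda^{-1}$ has symbol $|k|^{-1}$ for $k\ne0$ and annihilates constants. For a function $m$ on $\mathbf R^2$, the operator $m_n$ is the Fourier multiplier with symbol $m(k/n)$.

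Fix a radial $K\in C_c^\infty(B(0,1))$ with integral 1 whose moments of orders $1,\dots,\lceil s\rceil+1$ vanish. Put $K_\lambda(y)=\lambda^2K(\lambda y)$ and $\bar f=K_\lambda*f$. Then $f-\bar f$ is a continuous analogue of the higher-order increments of Chan and Wood (2004). Since $|1-\hat K(\xi)|\le C\min(1,|\xi|^{s+1})$, the bound $\|\theta\|_{H^s}\le M$ with $s>3$ implies

$$\|\theta-\bar\theta\|_2\le C\lambda^{-s},\qquad\|\Lambda^{-1}(\theta-\bar\theta)\|_2\le C\lambda^{-s-1},\qquad\|\theta-\bar\theta\|_{C^1}\le C\lambda^{-1}. \tag{A.1}$$
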